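\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Exact regularity of the boundary sandpile]{The Limit Shape of the Boundary Sandpile\\ and its Exact Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The boundary sandpile of Aleksanyan and Shahgholian sweeps a point mass on $\Z^d$ onto the boundary of a growing cluster. They proved that its subsequential scaling limits have Lipschitz free boundary. We determine the exact regularity of this free boundary in every dimension $d\geq3$.

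The limit shape is unique and convex, as a consequence of work of Feldman and Smart. We prove that its boundary is $C^1$, and that for $d\geq 3$ the modulus of continuity of the normal is comparable to $1/\log(1/r)$, both from above and from below. In particular the boundary is not $C^{1,\alpha}$ for any $\alpha>0$. The normal derivative of the limiting odometer is continuous if and only if $d=2$. The loss of regularity is caused by corners of flat facets, whose existence we derive from a Liouville theorem for an anisotropic blow-up.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Background}
Scaling limits of lattice growth models are often described by free boundary problems. For the divisible sandpile one obtains an obstacle problem, and a point mass produces a ball \cite{LP}. Aleksanyan and Shahgholian \cite{AS} introduced the \emph{boundary sandpile}, in which the mass comes to rest on the boundary of the cluster. They showed \cite[Theorem 5.3]{AS} that for a point mass the scaled odometers converge along subsequences, and that each limit has a Lipschitz free boundary. They asked whether the limit is unique, which problem it solves, and what its geometry is.

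Feldman and Smart \cite{FS} studied the same lattice equation outside a convex set on which the solution is prescribed. They proved convergence to a Bernoulli problem whose boundary slope is an explicit discontinuous function of the normal. The limiting domain is convex and has a facet in every rational direction. Feldman and Po\v{z}\'ar \cite{FP} gave another proof of the underlying comparison principle.

These works do not determine how smooth the free boundary is. If the slope jumps at a single direction, the convex problem reduces to the one treated by Chang-Lara and Savin \cite{CLS}, and the optimal regularity is $C^{1,1/2}$; see \cite[Section 9]{FH}. For the lattice, the slope jumps along every great subsphere orthogonal to an integer vector. When $d\geq3$ these subspheres cross. We show that this destroys all H\"older continuity of the normal.

\subsection{The model}

\subsubsection{Constants}
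The letters $c,C$ denote positive constants which may change from line to line, and $a\asymp b$ means $cb\leq a\leq Cb$. Balls are open.

\subsubsection{Lattice notation}
Put $\cL U(x)=\sum_{y\sim x}(U(y)-U(x))$. The \emph{interior} of $V\subset\Z^d$ consists of the sites of $V$ with all their neighbours in $V$. The remaining sites of $V$ form $\partial V$.

\subsubsection{The process}
Place mass $n>1$ at the origin. A visited site topples, sharing all its mass equally among its neighbours, if it is interior to the visited set or carries more than $n^{1/d}$. Let $V_n$ be the final visited set and $u_n(x)$ the total mass emitted from $x$. We only use the following description \cite[Theorem 4.2]{AS}. For finite $V\ni0$, let $w$ solve $\cL w=-2dn\delta_0$ in the interior of $V$ and vanish elsewhere. Then $V_n$ is the smallest $V$ for which $n\delta_0+\frac1{2d}\cL w\leq n^{1/d}$ on $\partial V$, and $u_n$ is the corresponding $w$. We set
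$$
h=n^{-1/d},\qquad U_n=\frac{h}{2d}\,u_n,\qquad u_h(x)=hU_n(x/h).
$$
Thus $u_h$ is the scaled odometer of \cite{AS} divided by $2d$.

\subsection{Main results}
We first show that $u_h$ converges, without passing to a subsequence, to the Green's function of a convex domain $\Omega$ (Propositions \ref{P-convex} and \ref{P-unique}). This part transfers the results of \cite{FS} to a point mass. Our main result, Theorem \ref{T-main}, concerns the modulus of continuity
$$
\varpi(r)=\sup\{|\nu(x)-\nu(y)|:\ x,y\in\partial\Omega,\ |x-y|\leq r\}
$$
of the outer unit normal $\nu$. We prove that \emph{in every dimension $d\geq3$,}
\begin{equation}\label{main}
\frac{c}{\log(1/r)}\ \leq\ \varpi(r)\ \leq\ \frac{C}{\log(1/r)}\qquad\text{for all }0<r<\tfrac12 .
\end{equation}
So $\partial\Omega$ is $C^1$, but neither $C^{1,\alpha}$ nor $C^{1,\mathrm{Dini}}$. For $d=3$ the lower bound holds near every extreme point of $\overline\Omega$. The upper bound holds also for $d=2$, where we do not claim that it is sharp. The normal derivative of the limiting odometer is continuous on $\partial\Omega$ exactly when $d=2$.

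The upper bound (Proposition \ref{P-C1}) is a quantitative form of the known fact that Hopf's lemma in a convex domain requires a Dini condition; see \cite{AN}, and \cite{LZ} for related iterations. Most of the paper is devoted to the lower bound. In Section \ref{S-corners} we prove that some facets have corners, and in Section \ref{S-shape} we show that one corner forces the lower bound at every small scale.

\section{The scaling limit}

\subsection{The critical slope}
Let $p_k(q)$ be the probability that simple random walk from the origin is at $q$ after $k$ steps. For $\nu\in\Sp^{d-1}$ put
\begin{equation}\label{Q}
Q(\nu)=\frac1{\sqrt{2d}}\exp\Big(\frac12\sum_{q\in\Z^d,\ q\cdot\nu=0}\chi(q)\Big),\qquad \chi(q)=\sum_{k\geq1}\frac{p_k(q)}k>0,
\end{equation}
and let $Q_0=\min Q$. The local limit theorem gives $\chi(q)=(c_d+o(1))|q|^{-d}$. Hence the terms with $|q|>R$ contribute $O(1/R)$ to the sum in \eqref{Q}, uniformly in $\nu$. It follows that $Q$ is bounded and upper semicontinuous, and that for $q\in\Z^d$
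\begin{equation}\label{drop}
\limsup Q(\nu_k)\leq e^{-\chi(q)}Q(\nu)\quad\text{if }\nu_k\to\nu,\ \ q\cdot\nu=0,\ \ q\cdot\nu_k\neq0 .
\end{equation}

We use two results of Feldman and Smart.\footnote{In \cite{FS} the formula for $1/Q$ is obtained from the Fourier coefficients of $\log(1-\frac1d\sum_j\cos\theta_j)$, which are the numbers $-\chi(q)$. We follow the numbering of the arXiv versions of \cite{AS} and \cite{FS}.}

\begin{theorem}[{\cite[Theorems 1.1, 1.2 and Lemma 2.3]{FS}}]\label{T-FS}\
\begin{itemize}
\item[(a)] For $\nu\in\Sp^{d-1}$ and $\beta>0$ there is $W\geq0$ on $\Z^d$ which vanishes on $\{x\cdot\nu\geq0\}$, satisfies $\cL W=0$ elsewhere, and differs from $\beta(-x\cdot\nu)_+$ by a bounded function. Moreover $\cL W\leq\cL W(0)=\beta/Q(\nu)$.
\item[(b)] Let $W_k$ be the least function with $W_k\geq k\one_{B_{k\rho}}$ and $\cL W_k\leq\one_{\{W_k=0\}}$, where $\rho>0$ is fixed. As $k\to\infty$, the functions $k^{-1}W_k(kx)$ converge uniformly to a continuous function whose positivity set is bounded and convex.
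\end{itemize}
\end{theorem}

\subsection{Convexity}
Call $U\geq0$ \emph{admissible} if $\cL U+h^{1-d}\delta_0\leq\one_{\{U=0\}}$.

\begin{lem}\label{L-least}
$U_n$ is the least admissible function. Consequently $U_n\leq W$ in $D\subset\Z^d\setminus\{0\}$ whenever $W\geq0$, $\cL W\leq\one_{\{W=0\}}$ in $D$, and $U_n\leq W$ at the sites outside $D$ adjacent to $D$.
\end{lem}

\begin{proof}
The infimum $U$ of all admissible functions is admissible, and $U\leq U_n$. By minimality, $\cL U+h^{1-d}\delta_0=0$ on $\{U>0\}$, and this set contains the origin.

We use the reflection argument of \cite[Theorem 4.5]{AS}. Let $x\mapsto x^*$ be a lattice-preserving reflection in a hyperplane which misses the origin and has normal $e_i$ or $e_i\pm e_j$. On the open side not containing the origin, replace $U(x)$ by $\min\{U(x),U(x^*)\}$. The new function is admissible: at all neighbours of a site where it differs from $U$, it is bounded by the reflection of $U$. Hence $U(x)\leq U(x^*)$ on that side.

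Let $U(x)=0$, with say $x_1=\max_i|x_i|$. It follows that $U$ vanishes at $x+e_1$ and at all its neighbours. So if $V$ consists of $\{U>0\}$ and its neighbours, the interior of $V$ is exactly $\{U>0\}$. Therefore $V_n\subset V$, and $U_n\leq U$ by the maximum principle.

For the last claim, replacing $U_n$ by $\min\{U_n,W\}$ in $D$ gives an admissible function.
\end{proof}

By \cite[Proposition 5.2, Theorem 5.3 and its proof]{AS}, the $u_h$ are uniformly Lipschitz away from the origin, and every sequence $h\to0$ has a subsequence along which $u_h\to u$ locally uniformly in $\R^d\setminus\{0\}$. The set $\Omega=\{u>0\}$ is a bounded neighbourhood of the origin, and $\Delta u=-\delta_0$ in $\Omega$. Fix such a subsequence.

\begin{prop}\label{P-convex}
The domain $\Omega$ and all sets $\{u>s\}$, $s>0$, are convex. In $\Omega\setminus\{0\}$, with $\nu=-\nabla u/|\nabla u|$,
\begin{equation}\label{sub}
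|\nabla u|\geq Q(\nu).
\end{equation}
For every $\e>0$ we eventually have $(1-\e)\Omega\cap h\Z^d\subset hV_n\subset(1+\e)\Omega$.
\end{prop}

\begin{proof}
Let $w_{\rho,1}$ be the limit in Theorem \ref{T-FS}(b), and put $w_{\rho,\mu}(x)=\mu w_{\rho/\mu,1}(x/\mu)$. This is the limit for the value $\mu$ on $B_\rho$, and it is nondecreasing in $\rho$.

Fix $\e>0$. Since $u$ differs from the fundamental solution by a bounded function near $0$, for small $\rho$ there is $\mu$ with $\mu<u<(1+\e)\mu$ on $\partial B_\rho$. The minimality of $W_k$ and Lemma \ref{L-least} give, outside $B_\rho$,
$$
w_{\rho,\mu}\leq u\leq w_{\rho,(1+\e)\mu}\leq w_{(1+\e)\rho,(1+\e)\mu}.
$$
Hence $K\subset\Omega\subset(1+\e)K$ for the convex set $K=\{w_{\rho,\mu}>0\}$. As $\e$ is arbitrary, $\Omega$ is convex. Its Green's function $u$ is a limit of normalized capacitary potentials of convex rings, so it has convex superlevel sets \cite{Lewis,CS}. By Hopf's lemma $\nabla u\neq0$.

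Fix a unit vector $\nu$. Let $s^*=\sup_\Omega x\cdot\nu$, and $T(s)=\max_{x\cdot\nu=s}u$ for $0<s\leq s^*$. Apply Lemma \ref{L-least} in $\{hx\cdot\nu>s\}$ to a translate of the function in Theorem \ref{T-FS}(a), with $\beta=Q(\nu)$. We choose the translate so that its rescaling tends to $(T(s)+\e+Q(\nu)(s-x\cdot\nu))_+$. Letting $\e\to0$, we get
$$
s^*\leq\limsup\ \max_{hV_n}x\cdot\nu\leq s+T(s)/Q(\nu).
$$
Letting $s\to s^*$ gives the outer inclusion. The inner one follows from $u_h\to u$.

The function $T(x\cdot\nu)$ is a supremum of translates of $u$, hence subharmonic, so $T$ is convex. If $\nu(X)=\nu$ and $s=X\cdot\nu$, then $T(s)=u(X)$ and $-|\nabla u(X)|$ is a subgradient of $T$ at $s$. Thus $|\nabla u(X)|\geq T(s)/(s^*-s)\geq Q(\nu)$.
\end{proof}

\section{Potential theory in the limit domain}

From now on all radii are smaller than a constant depending on $\Omega$. We write $F_\nu$ for the face of $\overline\Omega$ on which $x\cdot\nu$ is maximal.

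In a frame whose last axis points along $\nabla u$, the last row of $D^2u$ is $\nabla|\nabla u|$. The tangential block is negative semidefinite, with trace $-u_{dd}$. Hence
\begin{equation}\label{hess}
|D^2u|\leq C\big|\nabla|\nabla u|\big|,
\end{equation}
and $|\nabla u|$ does not decrease along the flow of $\nabla u$. By \eqref{sub}, following this flow for a length $r$ leads to a point at distance at least $cr$ from $\partial\Omega$. We call this \emph{lifting}. It reduces upper bounds for $|\nabla u|$ to bounds at interior points. Following the flow backwards gives $u\geq Q_0\dist(\cdot,\partial\Omega)$ in $\Omega$. We shall often use that $|\nabla u|$ is subharmonic.

\subsection{The upper bound}
For $y\in F_\nu$ let $t(x)=(y-x)\cdot\nu$, $B_r^+=B_r(y)\cap\{t>0\}$, and
\begin{align*}
\omega(y,r)&=r^{-1}\sup_{B_r(y)\setminus\Omega}t, & M(y,r)&=\sup_{\Omega\cap B_r(y)}|\nabla u|,\\
\Theta(y,r)&=\sup_{X\in\Omega\cap B_r(y)}|\nu(X)-\nu|, & A(y,r)&=|\nabla u(y-r\nu)|.
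\end{align*}
By convexity, $\omega$ is nondecreasing in $r$. We also have
\begin{equation}\label{transfer}
|\nu'-\nu|\leq C\omega(y,2r)\quad\text{if }y,z\in F_\nu,\ \ z'\in F_{\nu'}\cap B_r(z),\ \ (y-z)\cdot\nu'\geq0 .
\end{equation}
Indeed, $t\geq0$ at $z'+y-z$, and the hyperplane through this point orthogonal to $\nu'$ misses $\Omega$. Moving a distance $r$ in that hyperplane increases $t$ by $r\sin\angle(\nu,\nu')$. The angle stays away from $\pi$, since $\Omega$ contains a ball.

\begin{prop}\label{P-C1}
The boundary $\partial\Omega$ is $C^1$, and $\varpi(r)\leq C/\log(1/r)$. At each $y\in\partial\Omega$,
$$
u(x)=\sigma(y)\,t(x)_++o(|x-y|),\quad\text{where}\quad\sigma(y)=\limsup_{\Omega\ni X\to y}|\nabla u(X)|=\lim_{r\to0}A(y,r).
$$
Moreover
\begin{equation}\label{dini}
\int_0^{r/8}\omega(y,\rho)\frac{d\rho}\rho+\Theta(y,r/8)\leq C\big(M(y,r)-\sigma(y)\big).
\end{equation}
In particular $\sigma\geq Q_0$ is upper semicontinuous, and $\nu$ is continuous on $\overline\Omega\setminus\{0\}$.
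\end{prop}

\begin{proof}
Let $a(r)=\sup_{B_r^+}u/t$, so that $c\leq a(r)\leq M(y,r)\leq C$. The function $w=a(r)t-u$ is nonnegative and superharmonic in $B_r^+$. Suppose $w\geq\kappa r$ on a ball of radius $cr$ in $B_{3r/4}^+$. Then Hopf's barrier gives $w\geq c\kappa t$ in $B^+_{r/2}$, that is,
\begin{equation}\label{hopf}
c\kappa\leq a(r)-a(r/2).
\end{equation}

Let $x\in B^+_{r/4}\setminus\Omega$. By convexity, $\Omega$ misses a half of the hyperplane $\{t=t(x)\}$ whose edge passes through $x$. There $w=a(r)t(x)$. The maximum principle in $B_r(y)\cap\{t>t(x)\}$ shows that \eqref{hopf} holds with $\kappa=c\,\omega(y,r/4)$. Summing over dyadic radii, we bound the integral in \eqref{dini} by $C(a(r)-a(0+))$. As $\omega$ is monotone, $\omega(y,r)\leq C/\log(1/r)$. Now \eqref{transfer} with $z=y$ gives uniqueness of the normal and the bound on $\varpi$.

Every blow-up of $u$ at $y$ is Lipschitz, harmonic in $\{t>0\}$ and zero elsewhere. So it is a multiple of $t_+$, and by \eqref{hopf} the factor is $a(0+)$. Hence $|\nabla u|\to a(0+)$ non-tangentially, and lifting shows that $a(0+)$ is also the unrestricted upper limit.

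Finally let $M=M(y,r)$ and $\delta=M-\sigma(y)$. By \eqref{hopf} and Harnack's inequality, $Mt-u\leq C\delta r$ on $\{t=r/2\}\cap B_{3r/4}(y)$. Since $Mt-u$ is nondecreasing in $t$, we get $0\leq Mt-u\leq C\delta r$ in $B^+_{r/2}$. Thus each level surface lies there within $C\delta r$ of a hyperplane $\{t=\text{const}\}$. By convexity, its normals in $B_{r/8}(y)$ are within $C\delta$ of $\nu$.
\end{proof}

\subsection{The free boundary condition}

\begin{prop}\label{P-unique}
For every $\nu\in\Sp^{d-1}$,
\begin{equation}\label{BC}
\max_{F_\nu}\sigma=Q(\nu).
\end{equation}
No other bounded convex $C^1$ domain containing the origin has a Green's function with this property. Hence $u_h\to u$ along the full sequence.
\end{prop}

\begin{proof}
Each level surface has a point with normal $\nu$, and these points accumulate on $F_\nu$. So \eqref{sub} gives $\max_{F_\nu}\sigma\geq Q(\nu)$.

Conversely, let $y\in F_\nu$ and $0<\beta<\sigma(y)$, and use coordinates centred at $y$. If $r_n\to0$ slowly enough, then $u_h(r_nx)/r_n\to\sigma(y)t_+$ uniformly in $B_1$. For small $\delta>0$, the polynomial $\varphi=\beta t+\delta(2dt^2-|x|^2)$ touches this limit strictly from below at $0$. It has positive discrete Laplacian. So the minima of $u_h(r_nx)/r_n-\varphi$ tend to $0$ and correspond to sites $x_n$ with $U_n(x_n)=0$.

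A subsequence of $U_n(x_n+\cdot)$ therefore converges to some $U\geq\beta(-x\cdot\nu)_+$ with $U(0)=0$, $\cL U(0)\leq1$, and $\cL U=0$ on $\{x\cdot\nu<0\}$. Let $W$ be as in Theorem \ref{T-FS}(a). As $W-U$ is bounded above, the maximum principle in the half-space gives $W\leq U$. Hence $\beta/Q(\nu)=\cL W(0)\leq1$, which proves \eqref{BC}.

Let $\Omega_1,\Omega_2$ satisfy \eqref{BC}, and let $\lambda$ be least with $\Omega_1\subset\lambda\Omega_2$. For some $\nu$ the face $F_\nu$ of $\Omega_1$ lies in that of $\lambda\Omega_2$. Compare the two Green's functions at the point where $\sigma_1$ is largest on this face. This gives $Q(\nu)\leq\lambda^{1-d}Q(\nu)$. So $\Omega_1\subset\Omega_2$, and the roles can be exchanged.
\end{proof}

\subsection{Variation of the gradient across scales}

\begin{lem}\label{L-scales}
Let $y\in\partial\Omega$, $0<s\leq r$ and $\kappa\geq\Theta(y,20r)$.
\begin{itemize}
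\item[(a)] $A(y,s)\leq M(y,2s)\leq A(y,s)+C\kappa$.
\item[(b)] Each ball of radius $s/100$ centred on $\partial\Omega\cap B_s(y)$ contains a boundary point with $\sigma\geq M(y,2s)-C_1\kappa$.
\item[(c)] $A(y,r)-A(y,s)\leq C\kappa+C\int_s^r\omega(y,\rho/4)\,d\rho/\rho$.
\end{itemize}
\end{lem}

\begin{proof}
The derivatives of $u$ orthogonal to $\nu(y)$ are harmonic and $O(\kappa)$. Together with $\Delta u=0$, this gives $|D^2u|\leq C\kappa/\dist(\cdot,\partial\Omega)$ in $\Omega\cap B_{10r}(y)$. So $|\nabla u|=A(y,s)+O(\kappa)$ at the points of $\Omega\cap B_{4s}(y)$ at distance at least $cs$ from $\partial\Omega$. Lifting gives (a).

The function $M(y,2s)-|\nabla u|$ is nonnegative and superharmonic in $\Omega\cap B_{2s}(y)$, and is $O(\kappa)$ at $y-s\nu(y)$. Seen from that point, the boundary ball in (b) has harmonic measure at least $c$. This proves (b).

Integrating the bound on $D^2u$ gives $|u-A(y,\rho)t|\leq C\kappa\rho$ in $B_\rho^+$, for $\rho\leq r$. Suppose $u\geq\alpha t-\beta\rho$ in $B^+_\rho$, where $0\leq\alpha\leq C$. Then $(\alpha t-u-\alpha\rho\,\omega(y,\rho))_+$ is subharmonic in $B_\rho^+$, at most $\beta\rho$, and zero on $\{t=0\}$. So it is at most $C\beta t$ in $B^+_{\rho/2}$. Hence the assumed inequality holds at radius $\rho/2$, with $(\alpha,\beta)$ replaced by $(\alpha-C\beta,\,C\omega(y,\rho))$. Iterating from $\rho=r$ and using $\omega\leq C\kappa$, we obtain (c).
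\end{proof}

Suppose $y$ is not an interior point, relative to $\partial\Omega$, of its face $F=F_{\nu(y)}$. As $F$ is convex, one of the balls in (b) misses it. Thus
\begin{equation}\label{edge}
\sigma(y)\leq\limsup_{\partial\Omega\setminus F\ni z\to y}Q(\nu(z)).
\end{equation}

The next lemma will be used three times. It says that when the nearby normals fall into two families, $A$ can drop only at a rate set by the distance between the families.

\begin{lem}\label{L-two}
Let $z\in\partial\Omega$, $0<s<r$ and $\kappa\geq\Theta(z,20r)$. Let $Z_1,Z_2\subset\partial\Omega$ be nonempty closed sets whose union contains every point of $\partial\Omega\cap B_{2r}(z)$ with $\sigma\geq A(z,s)-C_1\kappa$. Let $z_i$ be a point of $Z_i$ nearest to $z$. Suppose that $y_i\in F_{\nu(z_i)}$ satisfies
$$
(y_i-z_i)\cdot\nu(z')\geq0\ \text{ for all }z'\in Z_i,\qquad M(y_i,64r)-\sigma(y_i)\leq\kappa .
$$
Then
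$$
A(z,r)-A(z,s)\leq C\kappa+C|\nu(z_1)-\nu(z_2)|\log(r/s).
$$
The last term can be omitted unless $z_1,z_2\in B_{2r}(z)$.
\end{lem}

\begin{proof}
Let $s\leq\rho\leq r$. By Lemma \ref{L-scales}(b), $Z_1\cup Z_2$ contains a $\rho/100$-net of $\partial\Omega\cap B_\rho(z)$. If a net point $z'$ lies in $Z_i$, then $z_i\in B_{2\rho}(z)$, and $|\nu(z')-\nu(z_i)|\leq C\omega(y_i,8\rho)$ by \eqref{transfer}.

Near $z$ the boundary is the graph of a convex function. Its gradient is a monotone map, so its oscillation on the ball of radius $\rho/4$ is at most $C$ times its oscillation on the net. To see this, test monotonicity at $x$ against a net point near $x+\rho\theta/2$, where $\theta$ is the direction in which the gradient at $x$ deviates from a fixed net value. Therefore
$$
\omega(z,\rho/4)\leq C\omega(y_1,8\rho)+C\omega(y_2,8\rho)+C|\nu(z_1)-\nu(z_2)|.
$$
The last term is present only if both sets meet the net. Now apply Lemma \ref{L-scales}(c) at $z$ and \eqref{dini} at $y_1,y_2$.
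\end{proof}

\section{Facets with corners}\label{S-corners}

In this section $d\geq3$.

\subsection{Reduction to three dimensions}
Write $x=(x',x'')\in\R^3\times\R^{d-3}$, identify $\R^3$ with $\{x''=0\}$, and put $\Sigma=\partial\Omega\cap\R^3$. By uniqueness, $u$ is even in each coordinate. So $\nu\in\Sp^2$ on $\overline\Omega\cap\R^3\setminus\{0\}$, and $u(x',x'')\leq u(x',0)$. Let $Q_*=\min_{\Sp^2}Q$, and set
$$
E=Q-Q_*,\qquad m=M-Q_*,\qquad f=|\nabla u|-Q_*\ \text{ in }\Omega,\qquad f=\sigma-Q_*\ \text{ on }\partial\Omega .
$$
Thus $f\geq E(\nu)\geq0$ in $\Omega\cap\R^3$, while $0\leq f\leq E(\nu)$ on $\Sigma$.

\begin{lem}\label{L-product}
Let $d\geq4$. There is $c_0>0$ with the following property. If $x\in\Sigma$ and $E(\nu(x))\leq c_0$, then near $x$ the domain $\Omega$ coincides with $(\Omega\cap\R^3)\times\R^{d-3}$. There, for $i,j\geq4$,
\begin{equation}\label{extra}
|\partial_i\partial_ju|\leq Cu,\qquad f(x',x'')=f(x',0)+O(|x''|^2).
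\end{equation}
\end{lem}

\begin{proof}
By \eqref{drop} there is $c_1>0$, independent of small $c_0$, such that $f\leq-c_1$ at all boundary points near $x$ with normal outside $\Sp^2$. Choose $r$ so small that this holds in $B_{100r}(x)$, that $m(x,100r)\leq2c_0$, and that $\Theta(\cdot,20r)\leq c_0$.

Suppose such a boundary point $z$ lies in $B_r(x)$. Then $A(z,r)\geq Q_*-Cc_0$ by Lemma \ref{L-scales}(a), and $A(z,s)=Q_*-c_1/2$ for some $s<r$. Apply Lemma \ref{L-two} with $\kappa=2c_0$, with $Z_1=Z_2=\{\nu\in\Sp^2\}$, and with $y_i$ the projection of $z_i$ onto $\R^3$. It gives $c_1\leq Cc_0$, which is false for small $c_0$. So $\nu\in\Sp^2$ on $\partial\Omega$ near $x$, and $\Omega$ is a product there.

Difference quotients of $u$ in $x''$ are then bounded, harmonic, and zero on $\partial\Omega$. Since $\Omega$ is convex, they are $O(\dist(\cdot,\partial\Omega))$ in a smaller neighbourhood, hence Lipschitz. Repeating this shows that $\partial_i\partial_ju$ is Lipschitz and vanishes on $\partial\Omega$. Together with evenness, this gives \eqref{extra}.
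\end{proof}

Fix a primitive vector $p\in\Z^3$. If $d=3$ it is arbitrary. If $d\geq4$ we require $E(p/|p|)\leq c_0$, which holds when $p$ is orthogonal to no short nonzero vector of $\Z^3$. We work in a small neighbourhood $\cU$ of $F_{p/|p|}\cap\R^3$ in which Lemma \ref{L-product} applies. Constants may now depend on $p$.

For $y\in\Sigma\cap\cU$, the function $f+Cr^2$ is nonnegative in $\Omega\cap B_{20r}(y)$. By \eqref{hess}, $|\Delta f|\leq C|D^2u|^2\leq C|\nabla f|/\dist(\cdot,\partial\Omega)$. Harnack's inequality and lifting give
\begin{equation}\label{doubling}
m(y,2r)\leq C\big(m(y,r)+r^2\big).
\end{equation}

\subsection{Walls}
For primitive $q\in\Z^3$ we call the great circle $\Sp^2\cap q^\perp$ a \emph{wall}. Its \emph{height} $E_q>0$ is the minimum of $E$ on it. Summing the asymptotics of $\chi$ over the last $d-3$ coordinates and over the multiples of $q$ gives $E_q=(c_*+o(1))|q|^{-3}$, with $c_*>0$. By \eqref{sub} we have the following confinement property.
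\begin{equation}\label{confine}
\begin{minipage}{0.8\textwidth}
If $z\in\Sigma$ and $m(z,r)<E_q$, then $q\cdot\nu$ does not change sign on $\Sigma\cap B_r(z)$.
\end{minipage}
\end{equation}
Indeed, $q\cdot\nu$ has no zero on the connected set $\Omega\cap\R^3\cap B_r(z)$.

Let $P\in\Sp^2$ be a rational direction close to $p/|p|$. We call the planar convex set $F=F_P\cap\R^3\subset\cU$ a \emph{facet}, and write $\partial F$ for its boundary in its plane. For a nonzero $\bn\in\R^3$ orthogonal to $P$, the \emph{edge} with normal $\bn$ is the set where $\bn\cdot x$ is maximal on $F$; it may be a point. A \emph{corner} is a point of $F$ whose normal cone in the plane has nonempty interior.

For $z\in\partial\Omega\cap\cU$, write $\nu(z)$ as a positive multiple of $P+\xi(z)$, with $\xi\perp P$. By convexity,
\begin{equation}\label{xi}
\xi(z)\cdot(z-y)\geq0\qquad\text{for all }y\in F.
\end{equation}
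For $\xi\neq0$, put $E_P(\xi)=E_q$ if a primitive $q\in\Z^3$ is orthogonal to both $P$ and $\xi$, and $E_P(\xi)=0$ if there is no such $q$. By \eqref{Q},
\begin{equation}\label{split}
E(\nu)\leq E_P(\xi)+C\sum_{q\in\Z^3,\ q\cdot\nu=0,\ q\cdot P\neq0}|q|^{-3}.
\end{equation}
For fixed $P$ the last sum tends to $0$ with $\xi$. Finally, let $Z(\bn)$ be the set of points of $\partial\Omega$ whose normal lies in the closed cone spanned by $P$ and $\bn$.

\begin{lem}\label{L-facet}\
\begin{itemize}
\item[(a)] If $z\in\Sigma$ and $q\cdot\nu(z)=0$, then the line $z+\R q$ contains a point of $\Sigma$ with $f\geq E_q$. In particular, the edge with normal $\bn$ contains a point with $f\geq E_P(\bn)$.
\item[(b)] If $y\in\partial F$, then $f(y)\leq E_P(\bn)$ for some outer normal $\bn$ of $F$ at $y$.
\item[(c)] On a segment in $F$, the function $f$ is at least the smaller of its end values.
\end{itemize}
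\end{lem}

\begin{proof}
For (a), maximize $u$ on the line $(1-\e)z+\R q$. At the maximum point $\nu$ lies on the wall, so $f\geq E_q$. Now let $\e\to0$. Part (b) follows from \eqref{edge}, \eqref{xi}, \eqref{split} and the upper semicontinuity of $E_P$. Part (c) holds because $\sigma(y)=\lim_{t\to0}u(y-tP)/t$ and the superlevel sets of $u$ are convex.
\end{proof}

\subsection{A sequence of thin facets}
Choose $p'$ so that $p,p'$ are part of a basis of $\Z^3$. Let $P=P_L$ be the direction of $Lp+p'$, and let $F=F_L$ be its facet. The rest of this section proves the following.

\begin{prop}\label{P-corner}
For infinitely many $L$, the facet $F_L$ has a corner.
\end{prop}

We argue by contradiction, and \emph{assume from now on that $F_L$ has no corner for all large $L$}. Then $F_L$ is a planar convex body with $C^1$ boundary.

The plan is as follows. Through $P_L$ pass walls of height about $L^{-3}$, at angles about $1/L$ from one another. Lemma \ref{L-forbid} describes a configuration of two consecutive walls which cannot occur without a corner. Lemmas \ref{L-arc} and \ref{L-choice} find a scale at which these walls survive a blow-up. A Liouville theorem for the blow-up then produces the forbidden configuration.

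Let $e$ be the direction of the primitive vector $p\times p'$. Complete $e,P$ to an orthonormal basis $e,b,P$, so that $P_{L+1}-P_L=L^{-2}(cb+o(1))$ with $c>0$. The lattice $\Z^3\cap P^\perp$ has covolume $|Lp+p'|$. So its $b$-coordinates are the integer multiples of $\lambda=|Lp+p'|/|p\times p'|\asymp L$. Its vectors with $b$-coordinate $\lambda$ are $\lambda(b-\tau_je)$, $j\in\Z$, where $\tau_j$ is an increasing arithmetic progression with step $\asymp1/L$.

Put $\bn(\tau)=e+\tau b$. Uniformly for bounded $\tau_j$,
\begin{equation}\label{heights}
\begin{gathered}
\eta_j:=E_P(\bn(\tau_j))=(c_*+o(1))\lambda^{-3}(1+\tau_j^2)^{-3/2},\\
E_P(\bn(\tau))\leq(\tfrac18+o(1))\eta_j\quad\text{for }\tau_j<\tau<\tau_{j+1}.
\end{gathered}
\end{equation}
The second line holds because the corresponding integer vector, if there is one, has $b$-coordinate at least $2\lambda$ in absolute value. Moreover,
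\begin{equation}\label{arith}
E(\nu)\leq E_P(\xi)+C_K|\xi|/L\leq C_KL^{-3}\quad\text{if }\xi\cdot e\neq0,\ \ |\xi|\leq KL^{-2}.
\end{equation}
Indeed, a vector $q$ in the sum \eqref{split} has $|q\cdot P|\geq c/L$, hence $|q|\geq c/(L|\xi|)$. So all nonzero vectors of $\Z^3\cap\nu^\perp$ have length at least $c_KL$, and at most $C_K(T/L)^2$ of them have length at most $T$. Dyadic summation gives \eqref{arith}.

By Lemma \ref{L-facet}(a),(b), for each $\tau$ we can choose $y(\tau)\in\partial F$ with outer normal $\bn(\tau)$ and $f(y(\tau))=E_P(\bn(\tau))$. We write $y_j=y(\tau_j)$, so that $f(y_j)=\eta_j$. For all but countably many $\tau$ we have $f(y(\tau))=0$.

\begin{lem}\label{L-forbid}
There is $\e>0$ such that the following is impossible for large $L$ and bounded $\tau_j$. There are $\eta,r>0$, a point $y\in F$, and a point $z=y(\tau)$ with $\tau_j<\tau<\tau_{j+1}$ and $f(z)=0$, such that $|y-z|<\e r$ and
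$$
(1-\e)\eta\leq f(x),\qquad m(x,r)\leq(1+\e)\eta\qquad\text{for }x=y,\ y_j,\ y_{j+1}.
$$
\end{lem}

\begin{proof}
By \eqref{dini} at $y$, we have $\Theta(z,20\e r)\leq\kappa:=C\e\eta$. Lemma \ref{L-scales}(a) gives $A(z,\e r)\geq Q_*+(1-C\e)\eta$, while $A(z,0+)=Q_*$. Choose $s<r'<\e r$ with
$$
A(z,s)=Q_*+\eta/3,\qquad A(z,r')=Q_*+\eta/2 .
$$
Then $m(z,2r')<\min\{\eta_j,\eta_{j+1}\}$ if $\e$ is small.

Since $z$ is not a corner, \eqref{xi} shows that $\xi$ points nearly along $\bn(\tau)$ at points of $\Sigma\setminus F$ close to $z$. By \eqref{confine}, on $\partial\Omega\cap B_{2r'}(z)$ the vector $\xi$ stays in the closed sector spanned by $\bn(\tau_j)$ and $\bn(\tau_{j+1})$. Where it is in the open sector, $f<\eta/4$ by \eqref{heights} and \eqref{arith}.

So Lemma \ref{L-two} applies to $Z(\bn(\tau_j))$ and $Z(\bn(\tau_{j+1}))$, with the points $y_j,y_{j+1}$. Both nearest points equal $z$. We obtain $\eta/6\leq C\e\eta$, which is false for small $\e$.
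\end{proof}

We fix this $\e$ for the rest of the section.

\subsection{Blow-up near a facet}
Take a point of $\partial F_L$ as the origin of orthonormal coordinates $(x_1,x_2,t)$ in $\R^3$. Let the $x_2$-axis point along the outer normal of $F_L$, and the $t$-axis along $-P_L$. Let $\ell,s,\eta\to0$ depend on $L$, with $s/\ell\to\theta\in\{0,1\}$ and $s^2/\eta\to0$. We rescale $x_1$ by $\ell$, and $x_2,t$ by $s$. Assume that
\begin{itemize}
\item the rescaled facets converge to a set $G$ which meets every line $\{x_1=\text{const}\}$;
\item for each $K$, we have $m(y,Ks)\leq C_K\eta$ at all $y\in F_L$ whose rescaled coordinates are at most $K$ in absolute value.
\end{itemize}
For $x=(x_1,x_2)$ and $t\geq0$, describe the level surfaces of $u$ by
$$
u\big(\ell x_1,\ sx_2,\ s(t+\eta v_L(x,t)/Q_*)\big)=Q_*st,
$$
with $t=0$ corresponding to $\Sigma$.

\begin{lem}\label{L-blow}
Along a subsequence, $v_L\to v$ locally uniformly on $\R^2\times[0,\infty)$. The limit is locally Lipschitz, convex in $x$, and solves $\theta^2v_{11}+v_{22}+v_{tt}=0$ in $\{t>0\}$. Its trace $v(\cdot,0)$ is nonnegative and vanishes on $G$. The function $\bar f=-v_t\geq0$ has the following properties.
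\begin{itemize}
\item[(a)] $f/\eta\to\bar f$ locally uniformly on $\{t>0\}$ and on the interior of $G$.
\item[(b)] If the rescaled points $y\in F_L$ tend to $x$, then $\limsup m(y,\rho s)/\eta\leq\sup_{B_{2\rho}(x,0)\cap\{t>0\}}\bar f$.
\item[(c)] If $E(\nu)\leq(B+o(1))\eta$ on the part of $\Sigma$ over an open subset of $\R^2$, then $\limsup_{t\to0}\bar f\leq B$ locally uniformly on that subset.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{dini} at points of $F_L$, we have $|\nu-P|\leq C\eta$ on bounded rescaled regions. So $v_L$ is well defined and convex in $x$, with $\partial_2v_L=O(1)$ and
\begin{equation}\label{vt}
\partial_tv_L=-f/\eta+O(\eta).
\end{equation}
It vanishes on the rescaled facet. Hence it is locally bounded, and by convexity locally Lipschitz, uniformly in $L$.

Consider the function $(Q_*t-u)/(\eta s)$ of the original coordinates. It equals $v_L(x,t)$ at the rescaled point $(x,t+O(\eta))$, so it also converges to $v$. By \eqref{extra} it solves the stated equation, with $s/\ell$ in place of $\theta$, up to an error $O(s^2/\eta)$. When all $d$ variables are rescaled by $s$, it is harmonic with bounded gradient, and it reflects oddly across the interior of $F_P$. Interior estimates give (a). Part (b) follows by lifting and \eqref{extra}. In (c), subharmonicity of $f$ gives $f/\eta\leq B+o(1)+Ct$ locally.
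\end{proof}

\subsection{The choice of scale}
For a compact interval $I$ of positive length, let $\Gamma$ be the arc of $\partial F$ from $y(\min I)$ to $y(\max I)$ with outer normals $\bn(\tau)$, $\tau\in I$. Let $R>0$ be its diameter.

\begin{lem}\label{L-arc}
There is an interval $I$ such that, for infinitely many $L$, we have $R\leq C/L$ and $m(y,R)\leq CL^{-2}$ for all $y\in\Gamma$.
\end{lem}

\begin{proof}
Let $w_L$ be the width of $F_L$ in the direction $b$. These are lengths of distinct sides of the projection of $\overline\Omega\cap\R^3$ along $e$, so they are summable. We restrict to a sequence of $L$ with $w_L+w_{L+1}=o(1/L)$.

Let $x=y(1)\in\partial F_L$ and $x'=y(-1)\in\partial F_{L+1}$. Put
$$
r=\sup\{\rho\leq1/L:\ m(x,\rho)\leq L^{-2}\},
$$
and define $r'$ likewise at $x'$. Both are positive, as $f=O(L^{-3})$ at $x$ and $x'$. By \eqref{doubling}, $m(x,Kr)\leq C_KL^{-2}$ for every $K$.

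Suppose that for some $K$ and infinitely many $L$, the normal of $\partial F_L$ turns through a fixed angle on the component of $\partial F_L\cap B_{Kr}(x)$ containing $x$. Then the lemma follows. The same holds for $x'$. We assume that neither happens, and derive a contradiction.

After rescaling by $r$, the facets then converge along a subsequence to a convex set $G\subset\{x_2\leq0\}$ containing the $x_1$-axis. Also $r=o(w_L)=o(1/L)$, so $m(x,2r)>L^{-2}$. Apply Lemma \ref{L-blow} with $\ell=s=r$ and $\eta=L^{-2}$. By part (b), $\bar f\not\equiv0$.

By \eqref{xi}, on $\Sigma\cap B_{Kr}(x)\setminus F_L$ the vector $\xi$ makes an angle $o(1)$ with the line $\R\bn(1)$. So \eqref{arith} and part (c) show that $\bar f$ vanishes on $\R^2\setminus G$. The convex function $v(\cdot,0)$ vanishes on the $x_1$-axis, hence does not depend on $x_1$. Thus $v$ and its $x_1$-translates have the same Cauchy data on $\{x_2>0\}$, and $v=v(x_2,t)$.

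We now use Lewy's device of squaring the gradient; see \cite[Section 2]{ACS}. The holomorphic function $\Psi=v_2+i\bar f$ of $x_2+it$ is locally bounded, with real or imaginary boundary values almost everywhere. So $\Psi^2$ extends to an entire function. It is not constant, because $\bar f>0$ for $t>0$. It takes positive values only on the real half-lines outside $G$, and it is monotone on each of them. By Picard's theorem it is a polynomial. Hence $v_2(x_2,0)\to\infty$ as $x_2\to\infty$.

Up to errors $o(L^{-2})$, we have shown two things. First, the normals on $\Sigma\cap B_{Kr}(x)$ lie on the line $P_L+\R(e+b)$. Second, for $K$ large they cover any prescribed initial segment of length $O(L^{-2})$ of the ray $P_L+\R_+(e+b)$. The same holds at $x'$ for the ray $P_{L+1}+\R_+(e-b)$.

The two rays cross transversally, at distance $\asymp L^{-2}$ from both vertices. So the limits of $L^2(\nu(z)-\nu(z'))$, for $z\in\Sigma\cap B_{Kr}(x)$ and $z'\in\Sigma\cap B_{Kr'}(x')$, fill a neighbourhood of $0$ in the plane $p^\perp$. On the other hand $(\nu(z)-\nu(z'))\cdot(z-z')\geq0$, and $x-x'$ is asymptotically orthogonal to $p$. This forces $|x-x'|\leq C\max\{r,r'\}$.

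If, say, $r\geq r'$, it follows that $P_{L+1}=\nu(x')$ lies within $o(L^{-2})$ of the line $P_L+\R(e+b)$. This is false.
\end{proof}

Put $\ell_i=b\cdot(y_{i+2}-y_{i-1})>0$.

\begin{lem}\label{L-choice}
For infinitely many $L$ there is an index $j$, with $\tau_j$ bounded, such that $\ell_j\leq C/L$ and $\ell_i\geq\ell_j/2$ for $|i-j|\leq L^{1/4}$. Moreover, for each integer $K$ and all large such $L$,
$$
m(y,K\ell_j/L)\leq C_KL^{-3}\qquad\text{for all $y$ on the arc from $y_{j-K}$ to $y_{j+K}$.}
$$
\end{lem}

\begin{proof}
Take $I$ from Lemma \ref{L-arc}. We are free to shrink it. For $y\in\Gamma$, let $Y=Y(y)$ be the distance from $b\cdot y$ to the ends of the interval $b\cdot\Gamma$, whose length is $\asymp R$.

Apply \eqref{xi} with the two ends of $\Gamma$. It shows that in $B_{|I|Y}(y)$, each nonzero $\xi$ is parallel to some $\bn(\tau)$ with $\dist(\tau,I)\leq C|I|$. The same holds for the outer normals of $F$ in that ball. We take $I$ so short that the $\eta_i$ in this range of $\tau$ all lie within a factor $1+\e/8$ of one number $\eta\asymp L^{-3}$.

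\smallskip
\noindent\textbf{Step 1.} \emph{There is $\gamma\in(0,1/2]$ such that}
\begin{equation}\label{decay}
m(y,\rho)\leq(1+\e/2)\eta+CL^{-2}(\rho/R)^\gamma\qquad\text{for }y\in\Gamma,\ \rho\leq R .
\end{equation}
By \eqref{dini}, $|\xi|\leq Cm(y,\rho)$ in $B_{\rho/8}(y)$. Some point of $\Gamma\cap B_{\rho/16}(y)$ has $Y\geq c\rho$. Next to it lies a boundary ball of radius $c\rho$ which misses $F_P$. On this ball $f\leq(1+\e/4)\eta+Cm(y,\rho)/L$, by \eqref{arith}. Subharmonicity and lifting give
$$
m(y,c'\rho)\leq(1-c)\,m(y,\rho)+c\big((1+\e/4)\eta+Cm(y,\rho)/L\big).
$$
So for large $L$, the quantity $(m-(1+\e/2)\eta)_+$ shrinks by the factor $1-c/2$ when $\rho$ is replaced by $c'\rho$. This proves \eqref{decay}.

\smallskip
\noindent\textbf{Step 2.} \emph{We have}
\begin{equation}\label{half}
m(y,\rho)\leq C\eta+CL^{-2}(Y/R)^\gamma(\rho/Y)^{1/2}\qquad\text{for }y\in\Gamma,\ \rho\leq|I|Y .
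\end{equation}
Reflect $u$ oddly across the interior of $F_P$. In $B_{|I|Y}(y)$ the function $f$ is subharmonic on the doubled domain. By \eqref{arith} and Lemma \ref{L-facet}(b), it is at most $C\eta$ on the part of the boundary of that domain inside the ball. The doubled domain misses a half-hyperplane with edge through $y$. In the ball slit along this half-hyperplane, the sphere has harmonic measure at most $C(\rho/Y)^{1/2}$ from any point of $B_\rho(y)$. With \eqref{decay}, this gives \eqref{half}.

\smallskip
\noindent\textbf{Step 3.} \emph{The choice of $j$.} There is $C_2$ such that
\begin{equation}\label{poly}
b\cdot(y_{i+1}-y_i)\geq L^{-C_2}R\qquad\text{whenever }\tau_i,\tau_{i+1}\in I .
\end{equation}
Otherwise \eqref{decay} would give the configuration of Lemma \ref{L-forbid}, with $y=y_i$ and $r=C|y_{i+1}-y_i|/\e$.

Discard the first three and last three indices with $\tau_i\in I$. On the remaining arc, parametrized by $\beta=b\cdot y$,
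$$
\int(Y/R)^{2\gamma-1}\frac{d\beta}R\leq C,\qquad\int\frac{d\beta}Y\leq C\log L .
$$
Split the indices into $\asymp\sqrt L$ blocks of length $\asymp\sqrt L$. On some block the first integral is $O(L^{-1/2})$ and the second is $o(1)$. On this block $Y=(1+o(1))Y_0$ for some $Y_0$, and its arc has length $o(Y_0)$. Some index $k$ in its middle third satisfies
$$
\ell_k\leq CL^{-1}Y_0(R/Y_0)^{2\gamma}.
$$

Let $j$ minimize $2^{|j-k|/L^{1/4}}\ell_j$ over the block. By \eqref{poly}, $|j-k|=O(L^{1/4}\log L)$. So $\ell_j\leq\ell_k$, and $\ell_i\geq\ell_j/2$ for $|i-j|\leq L^{1/4}$. Finally, \eqref{half} with $\rho=K\ell_j/L$ gives $m(y,\rho)\leq C\eta+C\sqrt KL^{-3}$.
\end{proof}

\subsection{A Liouville argument}

\begin{proof}[Proof of Proposition \ref{P-corner}]
Take $j$ from Lemma \ref{L-choice}, and blow up at $y_j$ with $\ell=\ell_j$ and $\eta=\eta_j$. Let $s/\ell\asymp1/L$ be the tangent of the angle between $\bn(\tau_j)$ and $\bn(\tau_{j+1})$. Then $s^2/\eta=O(1/L)$. With a suitable orientation of $x_1$, the normal $\bn(\tau_{j+i})$ corresponds after rescaling to the linear function $(i+o(1))x_1+x_2$. For $i=0,1$ there is no error term.

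The rescaled $x_1$-coordinate of $y_{j+i}$ is bounded for $-1\leq i\leq2$. For each fixed $i$ it is at least $c|i|-C$ in absolute value. So along a subsequence the facets converge to
$$
G=\{x_2\leq-g(x_1)\},
$$
where $g:\R\to[0,\infty)$ is convex and $g(0)=0$. For $i=0,1$, the function $g_i(x_1)=g(x_1)-ix_1$ tends to $+\infty$ as $|x_1|\to\infty$.

Lemma \ref{L-blow} applies with $\theta=0$. Thus, for each $x_1$, the limit $v$ is harmonic in $(x_2,t)$. We regard this pair as a complex number $\zeta$ with real part $x_2$.

Let $(\alpha_1,\alpha_2)$ be the gradient of $v_L(\cdot,0)$ at a point off the facet. On bounded sets, \eqref{xi} gives $|\alpha_1|\leq C\alpha_2$. By \eqref{heights} and \eqref{arith}, $E(\nu)\leq(1+o(1))\eta$ there. If $0<\alpha_1<\alpha_2$, then $E(\nu)\leq(\frac18+o(1))\eta$. By Lemma \ref{L-blow}(c), the boundary values of $\bar f$ satisfy
\begin{equation}\label{bv}
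\begin{minipage}{0.8\textwidth}
$\bar f\leq1$ outside $G$, and $\bar f\leq1/8$ near each point at which all subgradients of $v(\cdot,0)$ satisfy $0<\alpha_1<\alpha_2$.
\end{minipage}
\end{equation}

\smallskip
\noindent\textbf{Step 1.} \emph{Behaviour at infinity.} Fix $x_1$. The even extension of $\bar f$ is nonnegative and harmonic off the slit $[-g(x_1),\infty)$. By \eqref{bv} and the Herglotz representation,
\begin{equation}\label{herglotz}
\bar f=\tfrac32a\operatorname{Im}\sqrt{\zeta+g(x_1)}+f_0,\qquad a=a(x_1)\geq0,\quad0\leq f_0\leq1 .
\end{equation}
Put $S(\zeta)=\operatorname{Re}\zeta^{3/2}$ and $\tilde v=v+t$ for $t\geq0$, and extend both evenly in $t$. Then
\begin{equation}\label{asym}
\tilde v(x_1,\zeta)=aS(\zeta+g(x_1))+O(|\zeta+g(x_1)|),
\end{equation}
with an absolute constant. Indeed, the error is harmonic for $t>0$, vanishes on the real axis to the left of the slit, and has $t$-derivative $1-f_0\in[0,1]$. So its second derivatives are bounded by $C$ divided by the distance to the slit. Integrating twice along circles about the tip gives \eqref{asym}. The error is zero if $f_0\equiv1$. Across the open slit,
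\begin{equation}\label{riesz}
\Delta_\zeta\tilde v=2(1-f_0)\,dx_2\geq0 .
\end{equation}

By \eqref{asym}, $T^{-3/2}v(x_1,Tx_2,0)\to a(x_1)(x_2)_+^{3/2}$ as $T\to\infty$. This limit is convex on $\R^2$ and vanishes on the $x_1$-axis. So $a$ is constant.

Suppose $a=0$, so that $\bar f\leq1$. Take $z=y(\tau)$ with $\tau_j<\tau<\tau_{j+1}$ and $f(z)=0$. It lies within $Cs$ of a point $y$ of the segment $[y_j,y_{j+1}]$. By Lemmas \ref{L-facet}(c) and \ref{L-blow}(b), we have the configuration of Lemma \ref{L-forbid} with $r=2Cs/\e$. Hence $a>0$.

\smallskip
\noindent\textbf{Step 2.} \emph{For $i=0,1$ there is a minimum point $X_i$ of $g_i$ with}
\begin{equation}\label{exact}
\tilde v(X_i,\zeta)=aS(\zeta+g(X_i)).
\end{equation}
Let $W(x_1,\zeta)=\tilde v(x_1,x_2-ix_1,t)$, where $i$ is the index $0$ or $1$. This function is convex in $x_1$, and by \eqref{asym} it tends to $+\infty$ as $|x_1|\to\infty$. Put $\varphi_i=\min_{x_1}W$, which is superharmonic for $t>0$.

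At the corresponding minimum point for $v_L$, the normal lies on the wall of height $\eta_{j+i}$. So $f\geq(1-o(1))\eta$ there, and \eqref{vt} shows that $\varphi_i$ is nonincreasing in $t\geq0$. Hence $\varphi_i$ is superharmonic in the whole plane.

Fix $x_1$, and let $D=W(x_1,\cdot)-\varphi_i\geq0$. It vanishes on the half-line $(-\infty,-g_i(x_1)]$. So, by \eqref{riesz}, it is subharmonic in the whole plane. The function $S$ is nondecreasing in $x_2$ and grows like $x_2^{3/2}$. Hence \eqref{asym} gives $\varphi_i\geq aS(\zeta+\min g_i)-C(1+|\zeta|)$, and therefore $D=O(1+|\zeta|)$. Define
$$
D_+=W(x_1,\cdot)-\min_{x_1'\leq x_1}W(x_1',\cdot),\qquad D_-=W(x_1,\cdot)-\min_{x_1'\geq x_1}W(x_1',\cdot).
$$
By convexity, at each point one of these is zero and the other equals $D$. So both are subharmonic, and their positivity sets are disjoint.

We claim that one of them vanishes identically. The proof is the computation of Alt, Caffarelli and Friedman \cite{ACF}, improved by symmetry. Suppose that neither vanishes. Let $J_\pm(r)=\int_{|\zeta|<r}|\nabla D_\pm|^2$, and let $\theta_\pm$ be the angle of the longest arc of $\{D_\pm>0\}$ on $|\zeta|=r$. By subharmonicity and Wirtinger's inequality, for almost every large $r$,
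$$
J_\pm\leq\int_{|\zeta|=r}D_\pm\,\partial_rD_\pm\leq\frac{r\theta_\pm}{2\pi}J_\pm'.
$$
Both positivity sets are symmetric in the real axis and miss the point $-r$. One of them also misses the point $r$, so its arcs come in mirror pairs. Thus $2\theta_++\theta_-\leq2\pi$ or $\theta_++2\theta_-\leq2\pi$. In either case
$$
r\,(\log J_+J_-)'\geq\frac{2\pi}{\theta_+}+\frac{2\pi}{\theta_-}\geq(1+\sqrt2)^2>5 .
$$
But Caccioppoli's inequality gives $J_+J_-=O(r^4)$. This proves the claim.

The sets of $x_1$ with $D_+\equiv0$ and with $D_-\equiv0$ are closed and cover $\R$. The first contains all very negative $x_1$, and the second all very positive $x_1$. So they have a common point $X_i$, at which $W(X_i,\cdot)=\varphi_i$. This function is superharmonic, so $f_0\equiv1$ by \eqref{riesz}. This gives \eqref{exact}. Since $\varphi_i$ vanishes on $(-\infty,-\min g_i]$, the point $X_i$ minimizes $g_i$. In particular $\varphi_0=aS$.

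\smallskip
\noindent\textbf{Step 3.} \emph{The limit facet has a corner.} Let $X=-\min g_1$. Then
$$
g(x_1)\geq\max\{0,\,x_1-X\},\qquad g(X_0)=0,\qquad g(X_1)=X_1-X,
$$
so $X_0\leq X\leq X_1$. We claim that
\begin{equation}\label{kink}
\tilde v(X,\zeta)=aS(\zeta).
\end{equation}
By \eqref{exact} we may assume $X_0<X<X_1$. The function $D=\tilde v(X,\cdot)-aS$ is nonnegative and subharmonic, by Step 2. Convexity and \eqref{exact} give $\tilde v(X,\zeta)\leq aS(\zeta+C)$. Hence $D=O(1+|\zeta|^{1/2})$.

Let $x_2$ be real with $D(x_2)>0$. Then $v(\cdot,0)$ is larger at $(X,x_2)$ than at $(X_0,x_2)$ and at $(X_1,x_2+X-X_1)$, where it equals $aS(x_2)$. So all its subgradients at $(X,x_2)$ satisfy $0<\alpha_1<\alpha_2$. By \eqref{bv} and \eqref{riesz}, $\Delta D\geq\frac74\,dx_2$ on the set of such $x_2$.

By Jensen's formula, $\Delta D$ has mass $O(r^{1/2})$ in the disc $|\zeta|<r$. Hence $\int_{-r}^rD\,dx_2=O(r)$. In each half-plane $D$ is the Poisson integral of its values on $\R$, so its averages over the discs $|\zeta|<r$ are bounded. Thus $D$ is a bounded subharmonic function on the plane. It is therefore constant, hence zero. This proves \eqref{kink}.

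By \eqref{kink}, $\bar f(X,x_2,0)>1$ for $x_2<0$. So these points lie in $G$, by \eqref{bv}. Hence $g(X)=0$, and $(X,0)$ is the only point of $G$ at which $x_1/2+x_2$ is maximal.

\smallskip
\noindent\textbf{Step 4.} \emph{The contradiction.} Choose $\tau=\frac12(\tau_j+\tau_{j+1})+o(1/L)$ so that $z=y(\tau)$ has $f(z)=0$. After rescaling, $z\to(X,0)$. Let $r=\rho s$, with $\rho>0$ small and fixed. Let $y\in F$ be the point obtained by moving $z$ a distance $\e r/2$ in the negative $x_2$-direction.

By \eqref{kink} and Lemma \ref{L-blow}(a), $f(y)\geq\eta$ for large $L$. By \eqref{herglotz} and Lemma \ref{L-blow}(b), $m(\cdot,r)\leq(1+\e)\eta$ at $y$, $y_j$ and $y_{j+1}$, if $\rho$ is small. This contradicts Lemma \ref{L-forbid}, and the proposition is proved.
\end{proof}

\section{Shape analysis}\label{S-shape}

\subsection{The normal near a corner}

\begin{prop}\label{P-lower}
Let $d\geq3$, and let $F\subset\cU$ be a facet with a corner. Then $\sigma$ is discontinuous at some point of $F$. Moreover, for every neighbourhood of $F$ there is $c>0$ such that, for all small $r$, the neighbourhood contains points $z_1,z_2\in\partial\Omega$ with
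$$
|z_1-z_2|\leq4r,\qquad|\nu(z_1)-\nu(z_2)|\geq c/\log(1/r).
$$
\end{prop}

\begin{proof}
Let $P$ be the normal of $F$. The directions of walls through $P$ are dense, so $f>0$ at each corner, by Lemma \ref{L-facet}(a). Let $a^*$ be the supremum of $f$ over the corners. Heights accumulate only at $0$. So we can choose a corner $y$, with $a=f(y)$, such that no height lies in $[a,a^*)$.

Call a wall through $P$ \emph{high} if its height is at least $a$, and hence at least $a^*$. There are finitely many high walls, and at least one by Lemma \ref{L-facet}(b). By \eqref{split} there is $\delta>0$ such that
\begin{equation}\label{low}
E(\nu)\leq a-5\delta\qquad\text{for all $\nu\in\Sp^2$ near $P$ and on no high wall.}
\end{equation}
Fix $\kappa>0$ much smaller than $\delta$.

We first find the points $y_i$ needed in Lemma \ref{L-two}. Let $\bn$ be a direction of a high wall $q^\perp$ at $P$. On the edge with normal $\bn$ we have $f\leq E_q$. This holds at corners because $a^*\leq E_q$, and elsewhere by Lemma \ref{L-facet}(b). So $f\leq E_q+\kappa$ within some distance $2\rho$ of this edge.

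For $z'\in Z(\bn)$ close to $y$, Lemma \ref{L-facet}(a) gives a point $y'\in F_{\nu(z')}\cap\Sigma$ with $f(y')\geq E_q$. If $\nu(z')=P$, we take $y'$ on the edge. Otherwise we take it on the line parallel to $q$ through the projection of $z'$ onto $\R^3$. It is then within $\rho$ of the edge, since $\nu(z')$ approaches $P$ in the direction $\bn$ as $z'\to y$. In both cases
\begin{equation}\label{ridge}
(y'-z')\cdot\nu\geq0\ \text{ on }Z(\bn),\qquad M(y',\rho)-\sigma(y')\leq\kappa .
\end{equation}
We take one $\rho$ for all such $\bn$, so small that also $\Theta(\cdot,20\rho)\leq\kappa$.

Choose $\bn_0$ in the interior of the normal cone at $y$, and on no high wall. For small $\lambda_0>0$ let
$$
\mathcal K=\{z\in\Sigma\cap\cU:\ \xi(z)\in(0,\lambda_0]\,\bn_0\}.
$$
This set is connected, because the Gauss map of $\Sigma$ is a closed map with convex fibres. Its closure is $\mathcal K\cup\{y\}$, and it shrinks to $y$ as $\lambda_0\to0$. We fix $\lambda_0$ so that $\mathcal K$ is as close to $y$ as the preceding statements require, and within $\rho/64$ of it. By \eqref{low}, $f\leq a-5\delta$ on $\mathcal K$. So $\sigma$ is discontinuous at $y$.

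Let $r$ be small. The continuous function $A(\cdot,r)-Q_*$ exceeds $a-\delta$ at $y$, and is below $a-4\delta$ at a fixed point of $\mathcal K$. So it equals $a-3\delta$ at some $z\in\mathcal K$. By Lemma \ref{L-scales}(a), $A(z,s)-Q_*\geq a-C\kappa$ for $|z-y|\leq s\leq\rho$. Hence there are $s_0<r<s_1<|z-y|$ with
$$
A(z,s_0)-Q_*=a-4\delta,\qquad A(z,s_1)-Q_*=a-2\delta .
$$

Now $m(z,2s_1)<a$. By \eqref{confine}, on $\partial\Omega\cap B_{2s_1}(z)$ the vector $\xi$ stays in the closed sector between the two directions $\bn_1,\bn_2$ of high walls adjacent to $\bn_0$. By \eqref{low}, each point there with $f>a-5\delta$ lies in $Z(\bn_1)\cup Z(\bn_2)$.

Let $z_i\in Z(\bn_i)$ be nearest to $z$, so that $|z_i-z|\leq|y-z|$. In view of \eqref{ridge}, Lemma \ref{L-two} applies to both pairs of radii $(s_0,r)$ and $(r,s_1)$. In each case its left-hand side equals $\delta$, which exceeds $2C\kappa$. The first application forces $z_1,z_2\in B_{2r}(z)$. The second gives $\delta\leq C|\nu(z_1)-\nu(z_2)|\log(1/r)$.
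\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{T-main}
Let $d\geq2$. There is a bounded convex $C^1$ domain $\Omega$, with Green's function $u$ having its pole at the origin, such that the following hold.
\begin{itemize}
\item[(i)] As $n\to\infty$, $u_h\to u$ locally uniformly in $\R^d\setminus\{0\}$. For each $\e>0$ and all large $n$,
$$(1-\e)\Omega\cap h\Z^d\subset hV_n\subset(1+\e)\Omega .$$
\item[(ii)] The inner normal derivative $\sigma$ of $u$ exists at every boundary point, and $\max_{F_\nu}\sigma=Q(\nu)$ for all $\nu$. This determines $\Omega$ among bounded convex $C^1$ domains containing the origin. For rational $\nu$, the face $F_\nu$ has dimension $d-1$.
\item[(iii)] For $0<r<1/2$ we have $\varpi(r)\leq C/\log(1/r)$. If $d\geq3$, then also $\varpi(r)\geq c/\log(1/r)$.
\item[(iv)] $\sigma$ is continuous if and only if $d=2$.
\item[(v)] If $d=3$, the normals of facets with corners are dense in $\Sp^2$. The lower bound in {\rm(iii)} holds in every neighbourhood of every extreme point of $\overline\Omega$, with a constant depending on the neighbourhood.
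\end{itemize}
\end{theorem}

\begin{proof}
Propositions \ref{P-convex}, \ref{P-C1} and \ref{P-unique} give (i), the first two claims of (ii), and the upper bound in (iii).

For rational $\nu$, \eqref{drop} gives $\limsup_{\nu'\to\nu,\,\nu'\neq\nu}Q(\nu')<Q(\nu)$. By \eqref{edge}, a point of $F_\nu$ with $\sigma=Q(\nu)$ is therefore interior to $F_\nu$. This completes (ii).

For $d\geq3$, Propositions \ref{P-corner} and \ref{P-lower} give the lower bound in (iii) and the discontinuity of $\sigma$.

Let $d=2$. Inside a boundary segment, $\sigma$ is continuous by reflection. By \eqref{drop} and the tail bound for \eqref{Q}, $Q(\nu')\to Q_0$ as $\nu'\to\nu$ with $\nu'\neq\nu$. So at any other boundary point \eqref{edge} gives $\sigma=Q_0$. Since $\sigma\geq Q_0$ is upper semicontinuous, it is continuous there too. This proves (iv).

Let $d=3$. Then $p$ in Section \ref{S-corners} is arbitrary and $P_L\to p/|p|$, which gives the density statement. A neighbourhood of an extreme point contains an exposed point \cite[Theorem 18.6]{Rock}. It therefore contains $F_\nu$ for all $\nu$ in an open set, and so contains a facet with a corner. Proposition \ref{P-lower} finishes the proof.
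\end{proof}

\subsection{Concluding remarks and open problems}
The proof of Proposition \ref{P-corner} is indirect and applies only to thin facets. Two questions remain.

\smallskip
\noindent\textbf{Problem 1.} For $d=3$, does every facet have a corner? Does every edge of a facet end in corners?

\smallskip
\noindent\textbf{Problem 2.} For $d\geq4$ we found the singular points in a three-dimensional coordinate section. Does the lower bound in \eqref{main} hold near every extreme point, as it does for $d=3$?

\end{document}
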